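\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\CA}{\mathcal A}\nc{\CG}{\mathcal G}\nc{\CP}{\mathcal P}
\nc{\CS}{\mathcal S}\nc{\CT}{\mathcal T}\nc{\CB}{\mathcal B}
\nc{\sO}{\mathsf O}\nc{\sH}{\mathsf H}\nc{\sB}{\mathsf B}\nc{\fm}{\mathfrak m}
\nc{\cG}{{\check G}}\nc{\cT}{{\check T}}\nc{\cM}{{\check M}}
\nc{\cg}{{\check{\mathfrak g}}}\nc{\LG}{{}^L\!G}\nc{\pH}{{}^p\!H}
\nc{\Bun}{\on{Bun}}\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Ext}{\on{Ext}}
\nc{\Rep}{\on{Rep}}\nc{\Eig}{\on{Eig}}\nc{\Eis}{\on{Eis}}\nc{\Nilp}{\on{Nilp}}
\nc{\Hk}{\on{Hk}}\nc{\Gr}{\on{Gr}}\nc{\Spec}{\on{Spec}}\nc{\SSu}{\on{SS}}
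\nc{\fr}{{\on{fr}}}\nc{\irr}{{\on{irr}}}\nc{\eps}{\varepsilon}

\begin{document}

\title[Hecke eigensheaves as a crystal]{Hecke eigensheaves as a crystal and\\
geometric Langlands for non-split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible Langlands parameter has a unique Hecke eigensheaf, for
adjoint group schemes over a complex curve that need not be split. The main tool is a
connection on the family of categories of eigensheaves. It moves the problem to a generic
parameter with values in a torus, where it is solved by counting Harder--Narasimhan strata.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

In its original form, the geometric Langlands conjecture attaches a unique Hecke eigensheaf to
each irreducible local system on a curve. It makes sense for any reductive group scheme over the
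curve, and the proof in \cite{GLC} treats the constant ones. We prove it for adjoint group schemes,
constant or not. The new cases include the projective unitary groups, the non-split projective
orthogonal groups, the outer forms of $E_6$, and the triality forms of $D_4$.

The argument is independent of \cite{GLC}. It involves no Kac--Moody algebras, opers or
Whittaker coefficients, so it also gives a different proof for constant groups.

\ssec{The goal: eigensheaves for non-split groups}

\sssec{}\label{sss:setting}

Let $X$ be a smooth projective connected complex curve of genus $g\ge2$, and put $\pi=\pi_1(X,x)$.
Let $\CG$ be a semisimple group scheme of adjoint type over $X$, with fiber $G$, and let $\Bun$ be the
stack of $\CG$-torsors. The group $\pi$ acts on the Dynkin diagram of $G$; let $\Gamma$ be its image,
and put $\LG=\cG\rtimes\Gamma$.

If $g=2$, we assume throughout that $\Gamma$ fixes no component of type $A_1$. (Such a component
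gives a factor $\Bun_{\on{PGL}_2}$ of $\Bun$, which is the case treated in \cite{Dr}.)

A \emph{parameter} is a homomorphism $\sigma:\pi\to\LG$ lifting $\pi\to\Gamma$. It is
\emph{irreducible} if its image normalizes no proper parabolic subgroup of $\cG$.

\begin{thm}\label{t:main}
For every irreducible parameter $\sigma$ there is a non-zero constructible perverse Hecke eigensheaf
$F_\sigma$ on $\Bun$ with eigenvalue $\sigma$, whose endomorphisms as an eigensheaf are the scalars.
Every constructible perverse Hecke eigensheaf with eigenvalue $\sigma$ is a finite direct sum of
copies of $F_\sigma$. The singular support of $F_\sigma$ is nilpotent.
\end{thm}

\sssec{}

There is a version in families. Let $Z=\Spec(\sO)$ be the scheme of parameters, $Z^\irr$ the irreducible
locus, and $R=\sO^\cG$ the excursion algebra. Let $\CA$ be the DG category of all sheaves on $\Bun$
with nilpotent singular support, and $\CA^\heartsuit$ its perverse heart. Both are $R$-linear.

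\begin{thm}\label{t:family}
There is an Azumaya algebra $\mathbb A$ on the stack $Z^\irr/\cG$ with the following property.
If $f\in R$ vanishes outside $Z^\irr$, then $\CA[f^{-1}]^\heartsuit$ is equivalent to the abelian category of
quasi-coherent $\mathbb A$-modules on $Z[f^{-1}]/\cG$. Hecke functors correspond to tensoring with
the tautological vector bundles.
\end{thm}

One expects $\mathbb A$ to be split, and one expects an equivalence of DG categories over all of $Z/\cG$,
as in \cite{AG1,BN}. We prove neither of these stronger statements.

\sssec{Earlier work}

Eigensheaves were constructed for $\on{GL}_2$ in \cite{Dr}, for $\on{GL}_n$ in \cite{FGV,Ga}, and for
opers in \cite{BD}. For constant $\CG$, both theorems follow from \cite{GLC} and \cite{FR}.
For quasi-split groups, certain rigid ramified eigensheaves on $\mathbb P^1$ are constructed in \cite{HNY}.
We know of no earlier general existence or uniqueness theorem for outer forms.

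\ssec{The methods: finiteness and the crystal structure}

\sssec{}

Our starting point is the proof of the Gluing Conjecture by Arinkin and Gaitsgory \cite{AG2}.
They use the degree $2$ operators that define singular support to make a category into a crystal,
and then reduce their problem to topology. We use the automorphic counterpart of these operators,
a degree $2$ class $\theta$ in the derived Satake category.

Integrating $\theta$ over $X$ against a tangent vector to $Z$ gives a first order deformation of any
eigensheaf, and the eigenvalue moves in the direction of that vector. This is a concrete form of Beraldo's
idea that Hochschild cochains of the spectral side act on the automorphic category (\cite{Ber}; see also
\cite[Sect.~18]{BZSV}). A related connection is obtained from opers in the fourth paper of \cite{GLC}.

\sssec{}

To compare different fibers by means of a connection, one needs coherence. We prove that Hom spaces
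between the projective generators of $\CA^\heartsuit$ are finite over $R$ (Theorem~\ref{t:finite}).
The proof is a variant of Beilinson's spectral projector, as used in \cite{AGKRRV}; the statement has
arithmetic analogues in \cite{Xu,DHKM}. Consequently, the category of eigensheaves is the same
at all irreducible parameters and at generic \emph{toral} ones (Theorem~\ref{t:crystal}).

\ssec{The methods: counting in the cusp}

A generic toral parameter has a torus $S$ as its stabilizer. A simple eigensheaf there breaks into distinct
simple perverse sheaves, one for each character of $S$. On the other hand, the Harder--Narasimhan
stratification bounds the number of simple perverse sheaves with this parameter. The two counts have the
same leading term, which leaves room for only one simple eigensheaf. The behavior of eigensheaves near toral
parameters was studied, by other means, in \cite{BG2}.

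\ssec{Contents}

Part I treats the geometry of $Z$ (Sect.~\ref{s:Z}), singular support (Sect.~\ref{s:SS}), and
finiteness (Sect.~\ref{s:fin}). Part II constructs the connection (Sect.~\ref{s:crystal}).
Part III counts simple sheaves (Sect.~\ref{s:cusp}) and proves the main theorems (Sect.~\ref{s:end}).

\ssec{Conventions}

\sssec{Sheaves}

Sheaves are complexes of sheaves of $\BC$-vector spaces in the analytic topology, with no finiteness
condition. Stratifications are algebraic. For a Noetherian algebra $C$, a sheaf of $C$-modules is
\emph{$C$-constructible} if on each chart of finite type it is bounded and weakly constructible, with finitely
generated stalks. We use \cite{KS,Sch} for singular support, vanishing cycles and the perverse t-structure
on weakly constructible sheaves. A sheaf on $\Bun\times X$ is \emph{lisse} if it is locally constant along $X$.

\sssec{Groups}

Since $G$ is adjoint, $\CG$ is a pure inner form of a quasi-split group, and this twist does not change $\Bun$.
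So we take $\CG=(X'\times G)/\Gamma$, where $X'\to X$ is the $\Gamma$-cover and $\Gamma$ preserves a pinning.
Let $\CT\subset\CB\subset\CG$ be the resulting torus and Borel subgroup, $W$ the Weyl group of $G$, and
$\pi'=\pi_1(X')$.

The lattice $\Lambda=X^*(\cT)$ has a basis of fundamental coweights $\omega_i$ of $G$, permuted by $\Gamma$.
Let $\Gamma_i$ be the stabilizer of $i$, and put $X_i=X'/\Gamma_i$ and $\pi_i=\pi_1(X_i)$.
Let $V_i$ be the representation of $\cG\rtimes\Gamma_i$ of highest weight $\omega_i$.
Write $\bar\mu$ for the $\Gamma$-average of $\mu\in\Lambda$. These averages form a lattice
$\bar\Lambda\simeq\Lambda_\Gamma$, of rank $r$ say. The group $W^\Gamma$ acts on $\bar\Lambda$ as a
reflection group, with the dominant cone as a chamber.

\sssec{Hecke functors}

Let $\Hk$ classify a point $y\in X$, two torsors $\CP,\CP'$, and an isomorphism between them off $y$.
Let $p:\Hk\to\Bun$ record $\CP$, and let $q:\Hk\to\Bun\times X$ record $(\CP',y)$.
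Geometric Satake (\cite{MV}; see \cite[Sect.~12]{Laf} for non-split groups) attaches to $V\in\Rep(\LG)$ a kernel
$\CS_V$ and a functor
$$\sH^X_V(F)=q_*(p^*F\otimes\CS_V).$$
These have versions over powers of $X$, compatible with fusion. For $V\in\Rep(\cG)$ the functor is defined over $X'$,
and for $V_i$ over $X_i$. Its fiber at the base point is denoted $\sH_V$.
We normalize so that for highest weight $\lambda$, the torsor $\CP$ is a modification of $\CP'$ of type $\le\lambda$.

\bigskip
\centerline{\bf Part I: Hecke functors and finiteness.}

\section{The scheme of parameters}\label{s:Z}

\ssec{Normality}

By \cite{Ri}, $Z^\irr$ is the locus of closed orbits with finite stabilizer. It is the preimage of an
open subset of $\Spec(R)$, over which the fibers are single orbits.

\begin{prop}\label{p:Z}
The scheme $Z$ is an irreducible normal local complete intersection of dimension $(2g-1)\dim\cG$.
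The complement of $Z^\irr$ has codimension at least $2$.
\end{prop}

\begin{proof}
Given an extension of finite groups with kernel $N$, a homomorphism from $\pi$ to the quotient has
$$|N|^{2g-1}\Big(1+\sum_{\chi\ne1}\epsilon_\chi\,\chi(1)^{2-2g}\Big),\qquad|\epsilon_\chi|\le1,$$
lifts, where $\chi$ runs over the irreducible characters of $N$ \cite{Tu}. If $N=H(\mathbb F_q)$ with $H$ semisimple
and simply connected, then $\sum_{\chi\neq1}\chi(1)^{-2}\to0$ as $q\to\infty$ \cite[Theorem 1.1]{LS}.
Now $Z$ is a fiber of a map $\cG^{2g}\to\cG$, so its components have dimension at least $(2g-1)\dim\cG$.
By the Lang--Weil estimate, $Z$ is geometrically irreducible of this dimension modulo almost all primes, and hence
over $\BC$. In particular it is a local complete intersection.

A reducible parameter is conjugate into $\cM\check U\rtimes\Gamma$, where $\cM\check U$ is maximal among proper
$\Gamma$-stable standard parabolics. Put $u=\dim\check U$. The characters of $\cM^{\on{ab}}$ form a transitive
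permutation module, so the parameters for $\cM^{\on{ab}}$ have dimension $(2g-1)\dim\cM^{\on{ab}}+1$.
The count above, for $H=[\cM,\cM]$, shows that the scheme $Z_\cM$ of parameters for $\cM$ has dimension
$(2g-1)\dim\cM+1$.

The lifts of a point of $Z_\cM$ to $\cM\check U$ have dimension at most $2gu$. The dimension is $(2g-1)u$ if
$H^2(\pi,-)$ vanishes on the graded pieces of $\on{Lie}\check U$. The $\Gamma$-invariant central torus
$\mathbb G_m\subset\cM$ acts on these pieces with non-zero weights. So among the twists of a given point by
$\Hom(\pi,\mathbb G_m)$, only finitely many have non-zero $H^2$. Such points therefore have codimension at least
$2g$ in $Z_\cM$. Conjugation adds at most $u$ to the dimension. Thus the reducible locus has codimension at least
$$\min\big((2g-2)u-1,\ (2g-3)u+2g-1\big).$$
This is at least $2$ unless $(g,u)=(2,1)$, which was excluded in Sect.~\ref{sss:setting}.

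Finally, $Z^\irr$ is smooth, because $H^2(\pi,\cg_\sigma)$ is dual to $H^0(\pi,\cg_\sigma)=0$.
Normality follows from Serre's criterion.
\end{proof}

\sssec{}\label{sss:V0}

The stabilizers of points of $Z^\irr$ form finitely many conjugacy classes. Fix $V_0\in\Rep(\cG)$ whose
restriction to each of them contains all of its irreducible representations. Since $\cG$-invariants are exact,
an equivariant $\sO$-module $N$ with $\Hom_\cG(V_0,N)=0$ vanishes on $Z^\irr$: restrict its coherent
equivariant submodules to closed orbits.

\begin{lem}\label{l:Hartogs}
Let $R'$ be a localization of $R$, and let $N$ be an equivariant $\sO\otimes_RR'$-module such that
$\Hom_\cG(V_0,N)$ is finite over $R'$. Then $N$ is coherent over $Z^\irr$, and $N/\on{torsion}$ is finitely generated.
\end{lem}

\begin{proof}
The images of all maps $V_0\to N$ generate a finitely generated submodule $N'$, and $N=N'$ over $Z^\irr$.
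By Proposition~\ref{p:Z}, $N/\on{torsion}$ embeds in the reflexive hull of $N'$.
\end{proof}

\ssec{Toral parameters}\label{ss:toral}

A parameter $\rho$ is \emph{toral} if it takes values in $\cT\rtimes\Gamma$. By Shapiro's lemma, its class in
$H^1(\pi,\cT)$ amounts to the characters $\omega_i\rho$ of $\pi_i$, with one $i$ from each $\Gamma$-orbit.
We call $\rho$ \emph{generic} if $\rho(\pi')$ is Zariski dense in $\cT$.

Generic parameters exist. Indeed, $H^1(X',\BC)$ contains the regular representation of $\Gamma$. So for each
$\mu\ne0$, the condition $\mu\rho|_{\pi'}=1$ defines a proper subgroup of the torus $H^1(\pi,\cT)$.

A generic $\rho$ has a closed orbit, and its stabilizer is the torus $S=\cT^\Gamma$, with $X^*(S)=\bar\Lambda$.
An element of $\cG$ that conjugates $\rho$ to a toral parameter normalizes $\cT$, and its image in $W$ commutes
with $\Gamma$. Hence at most $|W^\Gamma|$ classes in $H^1(\pi,\cT)$ are conjugate to $\rho$.

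A maximal ideal $\fm\subset R$ is called \emph{good} if it is the image of an irreducible parameter or of a
generic toral one.

\section{Nilpotent singular support}\label{s:SS}

\ssec{Generators}

Covectors on $\Bun$ are Higgs fields $(\CP,\varphi)$. The cone $\Nilp$ of nilpotent ones is isotropic.
This follows from the constant case \cite{Gi}, because pullback to $X'$ multiplies the canonical $1$-form by $|\Gamma|$.
So on each chart, the objects of $\CA$ are weakly constructible for a fixed stratification. The category $\CA$
is stable under limits, colimits and perverse truncations, and $\CA^\heartsuit$ is stable under subquotients.

The following is a form of Beilinson's basic lemma \cite{Bei}.

\begin{lem}\label{l:test}
There is a countable family of constructible sheaves $\delta_\xi$ on $\Bun$ such that the functors
$\Psi_\xi=\on{RHom}(\delta_\xi,-)$ have the following properties.

\noindent{\em(a)} On $\CA$ they are t-exact and preserve limits and colimits.

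\noindent{\em(b)} For each quasi-compact open substack, some $\Psi_\xi$ is non-zero on every object of
$\CA$ that is non-zero there. An object $F\in\CA^\heartsuit$ is constructible if and only if all
$\Psi_\xi(F)$ are finite-dimensional.

\noindent{\em(c)} On arbitrary weakly constructible sheaves, $\Psi_\xi$ has finite perverse amplitude.
It takes $C$-constructible sheaves to complexes with finitely generated cohomology.
\end{lem}

\begin{proof}
Take countably many smooth charts $u:U\to\Bun$, with $U\subset\mathbb C^n$ closed, such that each quasi-compact open
lies in the image of one of them. Choose a Whitney stratification of the projective closure of $U$, compatible with the
hyperplane at infinity, whose conormals contain the pullback of $\Nilp$. Let $f$ be a generic quadratic polynomial,
$Y\subset U$ a generic fiber of $f$, and $j$ the inclusion of $U-Y$. Let $\delta$ be a suitable shift of $u_!j_*\BC$.
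Property (c) is clear.

For $F\in\CA$, transversality of $Y$ identifies $\on{RHom}(\delta,F)$ with a shift of $\on{R\Gamma}(U,Y;u^*F)$.
The closures of the fibers of $f$ are transverse to the strata at infinity, so there are no vanishing cycles at infinity.
Hence this complex is a finite extension of the vanishing cycles at the stratified critical points of $f$.
These are microlocal stalks at generic conormal covectors, and every stratum of $U$ occurs. This gives (a) and (b).
\end{proof}

It follows that the $\Psi_\xi$ are corepresented on $\CA$ by connective compact generators $Q_\xi$.
The objects $\pH^0Q_\xi$ are finitely generated projective generators of $\CA^\heartsuit$.

\ssec{Singular support and Hecke functors}

\sssec{}\label{sss:NY}

We recall a computation of Nadler and Yun \cite{NY}. It takes place on the formal disc at $y$, where $\CG$ is
constant. Let $w=(\CP,\CP',y)$ lie in the stratum $\Hk^\lambda$. The covector
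$dq^*(\varphi',\zeta)-dp^*\varphi$ is conormal to $\Hk^\lambda$ if and only if
\begin{equation}\label{e:NY}
\varphi=\varphi'\ \text{ off }y,\qquad\zeta=\pm\langle\lambda,\varphi(y)\rangle.
\end{equation}
The first condition puts $\varphi(y)$ in the parabolic subalgebra defined by the modification,
and $\lambda$ is paired with its Levi component. The second comes from differentiating $(t-y)^\lambda$ in $y$.

If $\varphi$ is nilpotent, then so is $\varphi'$, and $\zeta=0$. The sheaf $p^*F\otimes\CS_V$ is smooth-locally
an external product, and $q$ is proper on its support. So for $F\in\CA$, the sheaf $\sH^X_V(F)$ is lisse, with
fibers in $\CA$.

For constant groups, the converse is proved in \cite{AGKRRV}. We adapt that argument to morphisms.

\begin{prop}\label{p:converse}
Let $V=\bigoplus_iV_i$, and let $u:\delta\to\delta'$ be a map of locally bounded weakly constructible sheaves on $\Bun$.
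If $\sH^X_V(u)$ factors through a lisse sheaf, then the image of each $\pH^b(u)$ lies in $\CA$.
\end{prop}

\begin{proof}
Put $\Sigma=\SSu(\delta)\cup\SSu(\delta')$, and let $(\CP,\varphi)\in\Sigma$ be non-nilpotent. Choose $y$ such that the
semisimple part $s$ of $\varphi(y)$ is non-zero, and split $\CG$ near $y$. After conjugation, $M=Z_G(s)$ is a standard
Levi subgroup, and some $\lambda=\omega_i$ is central in $M$ and satisfies $\langle\lambda,s\rangle\ne0$.

Over the formal disc, decompose each representation into generalized eigenspaces of $\varphi$, grouped by
their eigenvalues modulo $t$. By Hensel's lemma, the projectors are polynomials in $\varphi$ over $\BC[[t]]$.
They define a reduction of $(\CP,\varphi)$ to $M$, and every modification on which $\varphi$ stays regular is a
modification of this $M$-torsor.

Let $\CP'$ be the modification of $\CP$ by $t^{-\lambda}$. We get $w=(\CP,\CP',y)\in\Hk^\lambda$ and a covector
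$(\varphi',\zeta)$ satisfying \eqref{e:NY}, with $\zeta\ne0$. The only weight of $V_i$ congruent to $\lambda$ modulo the
coroots of $M$ is $\lambda$, since any other would be longer. So $t^\lambda$ is isolated in
$\Gr_M\cap\overline{\Gr}{}^\lambda$. Hence $w$ is isolated among the modifications of $\CP'$ at $y$, of type $\le\lambda$,
on which $\varphi'$ is regular.

Replace $\Bun\times X$ by a smooth chart $U$, and $\Hk^{\le\lambda}$ by its base change. Near $w$ the latter is smooth,
$p$ is smooth, and $\CS_{V_i}$ is constant. Consider the germ at $(w;\varphi',\zeta)$ of
$$\{(w_1,\eta)\ :\ \eta\in T^*_{q(w_1)}U,\ \ dq^*\eta\in dp^*\Sigma\}.$$
By the previous paragraph, it is finite over $T^*U$. Its image is isotropic, and so has dimension at most $\dim U$.
Take a holomorphic function $f$ near $q(w)$ with differential $(\varphi',\zeta)$ and generic Hessian. The graph of $df$
meets this image in an isolated point. Thus $w$ is an isolated solution of $d(f\circ q)\in dp^*\Sigma$.

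For $K$ with $\SSu(K)\subset\Sigma$, let $m(K)$ be the stalk at $w$ of the vanishing cycles
$\Phi_{f\circ q}(p^*K)$. As $w$ is an isolated characteristic point, $m$ is t-exact up to a shift, and it is non-zero on
every perverse $K$ with $(\CP,\varphi)\in\SSu(K)$. By proper base change, $m(K)$ is functorially a direct summand of
$\Phi_f(\sH^X_{V_i}K)_{q(w)}$. This stalk of $\Phi_f$ vanishes on lisse sheaves, because $\zeta\ne0$.
So $m(u)=0$, and $(\CP,\varphi)$ is not in the singular support of the image of $\pH^b(u)$.
\end{proof}

\ssec{Recollections: the spectral action}

\sssec{}

By Sect.~\ref{sss:NY}, we have $\Rep(\Gamma^I)$-linear monoidal functors from $\Rep(\LG^I)$ to local systems
on $X^I$ with values in $\End(\CA)$, functorially in the finite set $I$. Hecke functors have continuous right adjoints,
so they preserve compactness. By \cite[Theorem X.1.1]{FS}, such data are equivalent to an action of perfect complexes on
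the derived stack of maps $X\to B\LG$ over $B\Gamma$; the constant case is in \cite{NY}.
By Proposition~\ref{p:Z}, this stack is $Z/\cG$.

Thus $\on{QCoh}(Z/\cG)$ acts on $\CA$. The tautological bundle attached to $V$, with its action of $\pi$, acts as $\sH_V$
with its monodromy. In particular $\CA$ is $R$-linear; we write $\CA_\fm$ for its localization at $\fm$.

The direct image of the structure sheaf of $Z$ is an algebra on $Z/\cG$. It acts by
$$F\mapsto F^\fr=\bigoplus_{V\text{ irreducible}}V^*\otimes\sH_V(F).$$
The object $F^\fr$ is a $\cG$-equivariant sheaf of $\sO$-modules with invariants $F$, and
\begin{equation}\label{e:univ}
\sH^X_V(F^\fr)\simeq F^\fr\boxtimes_\sO V_{\on{univ}},
\end{equation}
where $V_{\on{univ}}$ is the universal local system of free $\sO$-modules on $X$.

\sssec{}

For a commutative algebra $C$ and $\tau\in Z(C)$, let $\Eig_\tau$ be the following category. An object is a
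$C$-module $F$ in $\CA^\heartsuit$ with $C$-linear isomorphisms $\sH_V(F)\simeq V\otimes F$ for $V\in\Rep(\cG)$.
These must be natural in $V$, be compatible with tensor products, and carry the monodromy to the action of $\tau$.

A local system of perverse sheaves on $X^I$ is determined by its fiber and its monodromy. So this is the usual notion of a
Hecke eigensheaf, with all its fusion compatibilities. By Proposition~\ref{p:converse} applied to the identity, every
constructible eigensheaf lies in $\CA$.

\section{Finiteness and exactness}\label{s:fin}

\ssec{Finiteness over the excursion algebra}

\begin{thm}\label{t:finite}
For all $\xi$ and $\eta$, the $R$-module $\Psi_\eta(\pH^0Q_\xi)$ is finitely generated.
\end{thm}

We prove this by approximating $F=Q_\xi^\fr$ by $\sO$-constructible sheaves.

\sssec{Proof of Theorem~\ref{t:finite}, Step 1}

Let $V=\bigoplus_iV_i$. Consider the functors $\sH=\sH^X_V$ and $\mathsf T=(-)\boxtimes_\sO V_{\on{univ}}$ on sheaves of
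$\sO$-modules. They have left adjoints: $\sH^L$ is given by the dual kernel, and $\mathsf T^L$ by homology along $X$.
All four functors preserve $\sO$-constructibility.

We claim that any map $\delta\to F$ from an $\sO$-constructible sheaf factors as $\delta\to\delta'\to F$, where
$\delta'$ is $\sO$-constructible and $\sH\delta\to\sH\delta'$ factors through a lisse sheaf.

Put $K_1=\mathsf T^L\sH\delta$ and $K_2=\sH^L\mathsf TK_1$. By \eqref{e:univ} and adjunction, the map
$\sH\delta\to\sH F\simeq\mathsf TF$ factors as
$$\sH\delta\to\mathsf TK_1\to\sH K_2\to\sH F,$$
where the last arrow comes from a map $K_2\to F$. The composite of the first two arrows is adjoint to a map
$\sH^L\sH\delta\to K_2$. Let $\delta'$ be the push-out of $\delta\leftarrow\sH^L\sH\delta\to K_2$. It maps to $F$,
and $\sH\delta\to\sH\delta'$ factors through $\mathsf TK_1$. This proves the claim.

\sssec{Proof of Theorem~\ref{t:finite}, Step 2}

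The identity of $Q_\xi$ gives an element $e\in H^0\Psi_\xi(F)$, that is, a map $\delta_0=\delta_\xi\otimes\sO\to F$.
Iterating Step 1 gives $\delta_0\to\delta_1\to\cdots\to F$. By Proposition~\ref{p:converse}, each map
$\pH^b\delta_n\to\pH^b\delta_{n+1}$ factors through an object of $\CA^\heartsuit$. Consider the spectral sequences
$$H^a\Psi_\xi(\pH^b\delta_n)\Rightarrow H^{a+b}\Psi_\xi(\delta_n).$$
By Lemma~\ref{l:test}, $a$ ranges over a fixed finite interval, and the transition maps vanish for $a\neq0$. Hence
$$\on{colim}_nH^0\Psi_\xi(\delta_n)\simeq\on{colim}_nH^0\Psi_\xi(\pH^0\delta_n),$$
compatibly with the maps to $H^0\Psi_\xi(F)=\Psi_\xi(\pH^0F)$. So for large $n$, the element $e$ lies in $\Psi_\xi(K)$,
where $K$ is the image of $\pH^0\delta_n\to\pH^0F$.

The sheaf $K$ is $\sO$-constructible. It contains the summand $\pH^0Q_\xi$ of $\pH^0F$, which is generated by $e$.
Therefore the $\sO$-submodule of $\Psi_\eta(\pH^0F)$ generated by $\Psi_\eta(\pH^0Q_\xi)$ lies in $\Psi_\eta(K)$, and is
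finitely generated. It is $\cG$-stable, so its invariants are finite over $R$. These invariants are
$\Psi_\eta(\pH^0Q_\xi)$.\qed

\begin{cor}\label{c:simple}
A simple object of $\CA^\heartsuit$ is constructible and is killed by a maximal ideal $\fm\subset R$; we say that it lies
over $\fm$. Only finitely many simple objects over $\fm$ are non-zero on a given quasi-compact open substack.
\end{cor}

\begin{proof}
The simple objects $L$ with $\Psi_\xi(L)\ne0$ correspond to the simple modules over $\End(\pH^0Q_\xi)$,
which is a finite $R$-algebra. Now apply Lemma~\ref{l:test}(b).
\end{proof}

\ssec{Exactness of Hecke functors}

For constant groups, the next statement also follows from \cite{FR}.

\begin{prop}\label{p:exact}
If $\fm$ is good, the functors $\sH_V$ are t-exact on $\CA_\fm$.
\end{prop}

\begin{proof}
We first show that $\sH_VL$ is perverse for $L$ simple over $\fm$. The decomposition and relative hard Lefschetz theorems
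hold for projective direct images of arbitrary semisimple perverse sheaves \cite{Mo}. So $\sH_VL$ is a direct sum of
shifts of simple objects, and there are isomorphisms $\pH^{-a}\sH_VL\simeq\pH^a\sH_VL$ commuting with the monodromy.

Suppose that $\fm$ is irreducible. By Sect.~\ref{sss:V0}, over $R_\fm$ every tautological bundle is a summand of a
sum of copies of $V_0$. So the amplitude of $\sH_VL$ is bounded independently of $V$. Assume that $\sH_VL$ has cohomology
in a degree $a>0$. Then it has summands $L'[a]$ and $L'[-a]$ for some simple $L'$. The first gives a non-zero map
$\sH_{V^*}L'\to L[-a]$, so $\sH_{V^*}L'$ has cohomology in a degree $\ge a$. By the second, $\sH_{V^*\otimes V}L$ has
cohomology in a degree $\ge2a$. Iterating contradicts the bound.

Suppose that $\fm$ comes from a generic toral $\rho$, and work over the completion of $R$ at $\fm$.
Choose $\gamma\in\pi'$ such that $\rho(\gamma)$ separates the weights of $V$. By Hensel's lemma, the tautological bundle splits
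into generalized eigenbundles for $\gamma$, and on the closed orbit $BS$ these are the weight spaces. Applied to the $V_i$,
this shows that each character of $S$ extends to a line bundle. An isomorphism of bundles on the closed orbit lifts to a
morphism, by reductivity, and the lift is invertible, by Nakayama's lemma. So each eigenbundle is a sum of copies of one line bundle.

A line bundle acts invertibly on $\fm$-power torsion objects. So it takes $L$ to an indecomposable summand of $\sH_VL$,
that is, to a shift of a simple object. Thus each generalized eigenspace of $\gamma$ on $\sH_VL$ lies in one perverse degree.
By hard Lefschetz, that degree is $0$.

Now we treat all objects. The object $(\sH_VQ_\xi)_\fm$ is compact in $\CA_\fm$. So it is bounded above, and its top cohomology,
in degree $a$ say, is finitely generated. By Theorem~\ref{t:finite} and Nakayama's lemma, this cohomology has a simple
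quotient $L$ over $\fm$. Then $H^{-a}\Psi_\xi(\sH_{V^*}L)\ne0$, so $a=0$. Hence every $\sH_V$ is right t-exact on $\CA_\fm$.
Being right adjoint to $\sH_{V^*}$, it is also left t-exact.
\end{proof}

\bigskip
\centerline{\bf Part II: The crystal structure.}

\section{Moving the eigenvalue}\label{s:crystal}

\ssec{Statement of the result}

\sssec{}\label{sss:B}

Let $\sB$ be the $\sO$-linear category whose objects are the indices $\xi$, with morphisms
$$\sB(\eta,\xi)=H^0\Psi_\eta(Q_\xi^\fr).$$
These are the maps $Q_\eta^\fr\to Q_\xi^\fr$ of modules over the monad $(-)^\fr$. For $\tau\in Z(C)$, put
$\sB_\tau=\sB\otimes_\sO C$, using the underived tensor product.

Let $\fm$ be good, and suppose that $R\to C$ factors through $R_\fm$. By Proposition~\ref{p:exact}, $\Eig_\tau$ is abelian,
and $\Psi_\xi$ is corepresented on it by the projective object
$$Q^\tau_\xi=(\pH^0Q_\xi)_\fm^\fr\otimes_\sO C.$$
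So $\Eig_\tau$ is the category of right $\sB_\tau$-modules.

The isotypic components of $\sB(\eta,\xi)_\fm$ are given by $\Psi_\eta(\pH^0\sH_VQ_\xi)_\fm$. They are finite over
$R_\fm$ by Theorem~\ref{t:finite}, since $(\sH_VQ_\xi)_\fm$ is compact and connective. By Lemma~\ref{l:Hartogs},
\begin{equation}\label{e:coh}
\overline\sB(\eta,\xi):=\sB(\eta,\xi)_\fm/\on{torsion}\quad\text{is finitely generated over }\sO\otimes_RR_\fm.
\end{equation}

\begin{thm}\label{t:crystal}
Let $\sigma\in Z(\BC)$ lie over a good maximal ideal. Then $\sB_\sigma$ has finite-dimensional Hom spaces. For a suitable
embedding of the function field $\BC(Z)$ in $\BC((t))$, there is an isomorphism of categories, identical on objects,
$$\sB_\sigma\otimes_\BC\BC((t))\simeq\sB\otimes_\sO\BC((t)).$$
\end{thm}

\ssec{The class $\theta$}

\sssec{}

The kernels $\CS_V$ come from the local Hecke stack. Suppose given a morphism $\theta:\CS_{\mathbf 1}\to\CS_{\cg^*}[2]$ there.
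Over $X\times X$, with coordinates $(z,y)$, we can convolve $\theta$ at $z$ with $\CS_V$ at $y$ in either order.
By fusion, this gives two maps
$$\CS_{\mathbf 1\boxtimes V}\to\CS_{\cg^*\boxtimes V}[2].$$
Factorization identifies them off the diagonal $\Delta$, so their difference is a class with support in $\Delta$.
The kernels are universally locally acyclic over $X\times X$, so $\Delta^!$ and $\Delta^*[-2]$ agree on them.
The difference is therefore $a_V\cdot[\Delta]$ for a unique $a_V\in\Hom_{\LG}(V,\cg^*\otimes V)$.

\begin{lem}\label{l:theta}
One can choose $\theta$ so that each $a_V$ is the map given by the action of $\cg$ on $V$.
\end{lem}

\begin{proof}
The class $a_V$ depends linearly on $\theta$. So it suffices to find $\theta$ over $X'$, where $\CG$ is constant, and to average
over $\Gamma$. Also, $a_V$ is natural in $V$ and obeys the Leibniz rule for tensor products. So it suffices to treat those $V$
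on which the center of $\cG$ acts trivially.

By \cite[Theorems 2 and 5]{BF}, the Satake functor extends to a monoidal equivalence between perfect equivariant modules over
$U_\hbar(\cg)$ and the loop-rotation equivariant Satake category. Here $\cg$ and $\hbar$ have degree $2$, the kernel $\CS_V$
corresponds to the bimodule $U_\hbar\otimes V$, and the left and right actions of $\cg$ on a bimodule differ by $\hbar$ times the
derivative of the action of $\cG$.

Let $\theta$ be the canonical element of $(\cg\otimes\cg^*)^\cG\subset(U_\hbar\otimes\cg^*)^\cG$. Its two convolutions with
$\CS_V$ differ by $\pm\hbar$ times the action map. Pull back to the local Hecke stack over $X'$. Then $\hbar$ becomes
$\pm c_1(T_{X'})$, and $c_1(T_{X'})$ is also the restriction of $[\Delta]$ to $\Delta$. So, up to an overall sign which we absorb
in $\theta$, the map $a_V$ and the action map agree after multiplication by $c_1(T_{X'})$. Taking cohomology along the affine
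Grassmannian gives an equality in $\Hom(V,\cg^*\otimes V)\otimes H^2(X')$. Since $c_1(T_{X'})\ne0$, the two maps are equal.
\end{proof}

\sssec{}\label{sss:Leibniz}

For $F\in\Eig_\tau$, the class $\theta$ gives a natural map
$$F\boxtimes\BC_X\to\sH^X_{\cg^*}(F)[2]\simeq F\boxtimes_C\cg^*_\tau[2].$$
Let $u$ be a cocycle of degree $n$ on $X$ with coefficients in $\cg_\tau$. Pairing with $u$ and integrating over $X$ gives a
natural transformation $\theta_F(u):F\to F[n]$.

Let the identity of Lemma~\ref{l:theta} act on $F$, pair it with $u$ in the variable $z$, and integrate over $z$.
The class $[\Delta]$ is the kernel of the identity. So we obtain
\begin{equation}\label{e:Leibniz}
\sH^X_V(\theta_F(u))-\theta_F(u)\boxtimes\on{id}=\on{id}\boxtimes u_V
\end{equation}
as maps $F\boxtimes_CV_\tau\to F\boxtimes_CV_\tau[n]$. Here $u_V$ is the image of $u$ in the cohomology of $\End(V_\tau)$,
and a sign depending on $n$ has been absorbed in $\theta_F(u)$.

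Suppose that $u$ has compact support in $X-x$. Then $z$ ranges over $X-x$, and $(X-x)\times\{x\}$ does not meet $\Delta$.
Factorization thus trivializes the left-hand side over $y=x$. Since Lemma~\ref{l:theta} is an identity of classes with support in
$\Delta$, formula \eqref{e:Leibniz} then holds for classes relative to $\Bun\times\{x\}$.

\ssec{First order deformations}

Let $\fm$, $C$ and $\tau$ be as in Sect.~\ref{sss:B}, and let $\eps^2=0$.

\begin{prop}\label{p:deform}
For each lift $\tau'\in Z(C[\eps])$ of $\tau$, there is a $C$-linear functor $D:\Eig_\tau\to\Eig_{\tau'}$ with a natural exact
sequence $0\to F\to DF\to F\to0$, such that $\eps$ acts as the composite $DF\to F\to DF$.
\end{prop}

\begin{proof}
Write $\tau'=(1+\eps v)\tau$, with
$$v\in Z^1(\pi,\cg_\tau)=H^1(X,x;\cg_\tau)=H^1_c(X-x,\cg_\tau).$$
Fix a cocycle representing $v$, and let $DF$ be the fiber of $\theta_F(v):F\to F[1]$. This gives the exact sequence, and we let
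$\eps$ act as stated.

The functor $D$ is built from Hecke functors at points of $X-x$. By factorization, it commutes with the action of $\Rep(\cG)$
at $x$. We get isomorphisms
$$\sH_V(DF)\simeq D(\sH_VF)\simeq V\otimes DF,$$
natural in $V$ and compatible with tensor products.

It remains to find the monodromy. The lisse sheaves $\sH^X_V(DF)$ and $DF\boxtimes_CV_\tau$ are self-extensions of
$F\boxtimes_CV_\tau$, and we have just identified them over $x$. By the relative form of \eqref{e:Leibniz}, their Baer difference,
with its splitting over $x$, is $F\boxtimes_CV_{\tau'}$. So $\gamma\in\pi$ acts on $\sH_V(DF)\simeq V\otimes DF$ by
$\tau(\gamma)+\eps v(\gamma)\tau(\gamma)=\tau'(\gamma)$.
\end{proof}

\begin{cor}\label{c:first order}
There is an isomorphism of $C[\eps]$-linear categories $\sB_{\tau'}\simeq\sB_\tau[\eps]$ that is the identity modulo $\eps$.
\end{cor}

\begin{proof}
By projectivity, $Q^{\tau'}_\xi\to Q_\xi^\tau$ lifts to a map $Q^{\tau'}_\xi\to DQ^\tau_\xi$. This map is invertible modulo
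$\eps$, and its target is flat over $\BC[\eps]$, so it is invertible. Hence $\sB_{\tau'}$ is flat over $\BC[\eps]$, and $D$ gives a
$C$-linear section of $\sB_{\tau'}\to\sB_\tau$.
\end{proof}

\ssec{Proof of Theorem~\ref{t:crystal}}

Take $C=\BC[[t]]$, and choose an arc $\tau\in Z(C)$ centered at $\sigma$ such that $\sO\to C$ is injective.
To find one, pass to a resolution of $Z$ and send local coordinates to algebraically independent power series.
Let $\tau'(t)=\tau(t+\eps)$.

Base change along $t\mapsto t+\eps$ gives a functor $\sB_\tau\to\sB_{\tau'}$. Using Corollary~\ref{c:first order}, write it as
$b\mapsto b+\eps\nabla b$. Then $\nabla$ is a derivation for composition, and $\nabla(fb)=f'b+f\nabla b$ for $f\in C$.
So Taylor's formula
$$J(b)=\sum_{n\ge0}\frac{t^n}{n!}\,(\nabla^nb\bmod t)$$
defines a $C$-linear functor $J:\sB_\tau\to\sB_\sigma[[t]]$, which is the identity modulo $t$.

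The target has no $\sO$-torsion, so $J$ factors through $\overline\sB\otimes_\sO C$. Reducing modulo $t$, we see that the surjection
$\sB_\sigma\to\overline\sB\otimes_\sO\BC$ is bijective. By \eqref{e:coh}, the dimension $d$ of $\sB_\sigma(\eta,\xi)$ is finite.
By Nakayama's lemma, $\overline\sB(\eta,\xi)\otimes_\sO C$ is generated by $d$ elements, and $J$ maps it onto a free module of
rank $d$. Hence $\overline\sB\otimes_\sO C\simeq\sB_\sigma[[t]]$. Inverting $t$ proves the theorem.\qed

\bigskip
\centerline{\bf Part III: The cusp.}

\section{Simple sheaves with a toral parameter}\label{s:cusp}

\ssec{Harder--Narasimhan strata}

\sssec{}

Let $\nu(\CP)$ be $|\Gamma|^{-1}$ times the Harder--Narasimhan type of the pullback of $\CP$ to $X'$. It is a dominant element
of $\bar\Lambda\otimes\mathbb Q$ with bounded denominator. Write $\nu_i$ for its pairing with the $i$-th simple root.
The canonical reduction of the pullback is unique, so it descends to $X$. We use the following standard facts; see \cite{Beh}, and
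\cite{DG} for the constant case.

\smallskip\noindent(i) The strata $\Bun^\nu$ are locally closed and of finite type. The union $\Bun^{\ge\nu}$, taken for the
dominance order, is closed, and $\Bun^\nu$ is open in it.

\smallskip\noindent(ii) Let $P\subset\CG$ be the maximal parabolic attached to the $\Gamma$-orbit of $i$, with Levi quotient $M$.
If $\nu_i>0$, a torsor in $\Bun^\nu$ has a unique reduction to $P$ of maximal degree. If $\nu_i>2g-2$, the graded pieces of the
unipotent radical have no $H^1$. So $\Bun^\nu\to\Bun_M^\nu$ is a unipotent gerbe, and the two stacks have the same sheaves.

\smallskip\noindent(iii) If $\CP$ is a modification of $\CP'$ of type $\le\lambda$, then $\nu(\CP)\le\nu(\CP')+\bar\lambda$.
To see this, compare the maximal slopes of the bundles on $X'$ attached to irreducible representations of $G$.

\begin{lem}\label{l:translate}
Suppose that $\nu_i>2g-1$, and put $\nu'=\nu-\bar\omega_i$. If $K$ is supported on $\Bun^{\ge\nu}$, then $\sH^X_{V_i}K$ is
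supported on $\Bun^{\ge\nu'}\times X_i$. Its restriction to $\Bun^{\nu'}\times X_i$ is, up to a shift, the pullback of
$K|_{\Bun^\nu}$ along the central translation
$$\Bun_M^{\nu'}\times X_i\to\Bun_M^\nu,\qquad(\CP_M,y)\mapsto\CP_M(\omega_i\cdot y).$$
\end{lem}

\begin{proof}
The first claim is (iii). Let $\CP'\in\Bun^{\nu'}$, and let $\CP\in\Bun^{\ge\nu}$ be a modification of it of type $\le\omega_i$.
By (iii), $\nu(\CP)=\nu$. The canonical $P$-reduction of $\CP$ induces a reduction of $\CP'$.

The coweight $\omega_i$ is central in $M$. So among the modifications of type $\le\omega_i$, the one that raises the degree of a given
$P$-reduction the most is unique, and it is $t^{\omega_i}$. The maximal degrees for $\CP$ and $\CP'$ differ by exactly that amount.
Hence the reduction of $\CP'$ is the canonical one, and $\CP$ is its modification by $t^{\omega_i}$. Thus a single point
contributes to the stalk at $(\CP',y)$. It lies in the open stratum, where the kernel is constant.
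\end{proof}

\sssec{}

The \emph{type} $\nu(L)$ of a simple $L\in\CA^\heartsuit$ is the value of $\nu$ at the generic point of its support.
Thus $L$ is the intermediate extension of its restriction to $\Bun^{\nu(L)}$.

\begin{cor}\label{c:bounded}
For fixed $\fm$, the number of simple objects over $\fm$ of type $\nu$ is bounded independently of $\nu$.
\end{cor}

\begin{proof}
Let $L$ have type $\nu$, with $\nu_i>2g-1$. By Lemma~\ref{l:translate}, $\sH_{V_i}L$ has exactly one constituent of type
$\nu-\bar\omega_i$. This constituent lies over $\fm$ and determines $L$. So we are reduced to the finitely many $\nu$ with all
$\nu_i\le2g-1$, where Corollary~\ref{c:simple} applies.
\end{proof}

\ssec{Deep strata}

Call $\nu$ \emph{deep} if $\nu_i>2g-1$ for all $i$. Then $\nu\in\bar\Lambda$, and $\Bun^\nu=\Bun_\CB^\nu$ is a unipotent gerbe
over $\Bun_\CT^\nu$. The latter is a component of $\prod_i\on{Pic}(X_i)$, with one $i$ from each orbit. Its rank one local systems
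$E_\rho$ are indexed by $\rho\in H^1(\pi,\cT)$: translation by $\mu\cdot y$ has monodromy $\mu\rho$ in $y$.
Let $L(\nu,\rho)$ be the intermediate extension of $E_\rho$ to $\Bun$.

\begin{prop}\label{p:deep}
Let $\nu$ be deep.

\noindent{\em(a)} The simple objects of $\CA^\heartsuit$ of type $\nu$ are exactly the $L(\nu,\rho)$.

\noindent{\em(b)} Let $L(\nu,\rho)$ lie over $\fm$, and let $\sigma$ belong to the closed orbit over $\fm$.
If one of $\rho$ and $\sigma$ is a generic toral parameter, then they are conjugate.
\end{prop}

\sssec{Proof of (a)}

Let $L$ be simple of type $\nu$, and view its restriction as a sheaf $K$ on $\Bun_\CT^\nu$. By Lemma~\ref{l:translate}, the
pullback of $K$ under translation by $\omega_i\cdot y$ is lisse. So the component in $H^0(X_i,\Omega^1)$ of any covector in
$\SSu(K)$ vanishes at every $y$. Hence $K$ is a local system. It is simple and the fundamental group is abelian, so it has rank one.

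Conversely, for any $\nu\in\bar\Lambda$, let $\Eis^\nu$ be the $!$-pushforward of $E_\rho$ from $\Bun_\CB^\nu$ to $\Bun$.
We compute its Hecke transform as in \cite{BG1}. A Borel reduction of $\CP$ induces one of $\CP'$, and the resulting correspondence
is stratified by semi-infinite orbits, indexed by $\mu\in\Lambda$. On the $\mu$-th stratum the two $\CT$-torsors differ by
$\mu\cdot y$, and integration of $\CS_V$ along the orbit gives the weight space $V(\mu)$ \cite{MV}.
So over $X'$, the sheaf $\sH^X_V\Eis^\nu$ has a finite filtration whose graded pieces are shifts of
\begin{equation}\label{e:Eis}
V(\mu)\otimes\Eis^{\nu-\bar\mu}\boxtimes\,\mu\rho.
\end{equation}
It is therefore lisse, and $\Eis^\nu\in\CA$ by Proposition~\ref{p:converse}. For deep $\nu$, the sheaf $\Eis^\nu$ is the extension of
$E_\rho$ by zero, so $L(\nu,\rho)$ is a constituent of it.\qed

\sssec{Proof of (b)}

We establish two facts.

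\smallskip\noindent(1) \emph{Each constituent of $V\circ\sigma|_{\pi'}$ is $\mu\rho$ for some weight $\mu$ of $V$.}
Otherwise some $b\in\BC[\pi']$ kills all these characters while $\sigma(b)$ is not nilpotent on $V$. By \eqref{e:Eis}, $b$ acts
nilpotently on $\sH_V\Eis^\nu$. The function $\on{tr}(b^n|V)\in R$ acts on any $F$ as the composite
$$F\to\sH_{V^*}\sH_VF\xrightarrow{b^n}\sH_{V^*}\sH_VF\to F.$$
So for all large $n$ it kills $\Eis^\nu$, and hence vanishes at $\sigma$. This makes $\sigma(b)$ nilpotent, a contradiction.

\smallskip\noindent(2) \emph{The character $\omega_i\rho$ is a constituent of $V_i\circ\sigma|_{\pi_i}$.}
By Lemma~\ref{l:translate}, each $b\in\BC[\pi_i]$ acts on a non-zero restriction of $\sH_{V_i}L(\nu,\rho)$ by the scalar
$(\omega_i\rho)(b)$. By the Cayley--Hamilton identity on the tautological bundle, this scalar is an eigenvalue of $\sigma(b)$.
As $b$ is arbitrary, (2) follows.

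\smallskip

The closure of $\sigma(\pi')$ is reductive, so by (1) it is diagonalizable. If $\rho$ is generic, (2) shows that its dimension is the
rank of $\cG$, so it is a maximal torus. In both cases we may therefore assume that $\sigma(\pi')$ is dense in $\cT$.
By (1), $\rho$ is then generic, and $\mu\sigma=\phi(\mu)\rho$ on $\pi'$ for an injective endomorphism $\phi$ of $\Lambda$.

Again by (1), $\phi$ permutes the weights of every representation. It therefore permutes the vertices of their convex hull, so
$\phi(\lambda)\in W\lambda$ for all $\lambda$. A lattice is not a finite union of sublattices of smaller rank, so $\phi\in W$.
After conjugation, $\sigma=\rho$ on $\pi'$. For any $\gamma\in\pi$, the element $\sigma(\gamma)\rho(\gamma)^{-1}$ then centralizes
$\cT$, so $\sigma$ is toral. The constituent in (2) can only be the highest weight line. Hence $\omega_i\sigma=\omega_i\rho$ on $\pi_i$,
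and $\sigma=\rho$ in $H^1(\pi,\cT)$.\qed

\sssec{}

Fix a Euclidean norm on $\Lambda\otimes\mathbb R$ invariant under $W$ and $\Gamma$. Let $N(c)$ be the number of
$\chi\in\bar\Lambda$ with $|\chi|\le c$. It is asymptotic to a positive multiple of $c^r$.

\begin{cor}\label{c:count}
Let $\fm$ come from a generic toral parameter. Then there are simple objects over $\fm$. Among those with $|\nu(L)|\le c$, at most
$N(c)$ have deep type, and the number of the others is $O(c^{r-1})$.
\end{cor}

\begin{proof}
By Proposition~\ref{p:deep} and Sect.~\ref{ss:toral}, each deep $\nu$ is the type of at least one and at most $|W^\Gamma|$ simple
objects over $\fm$. The $W^\Gamma$-orbits of deep elements of $\bar\Lambda$ are free and disjoint. This gives the first bound.
The other types lie in a lattice, within a bounded distance of the walls. Apply Corollary~\ref{c:bounded}.
\end{proof}

\section{Proof of the main theorems}\label{s:end}

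\ssec{Eigensheaves at a generic toral parameter}

\begin{thm}\label{t:toral}
For a generic toral parameter $\rho$, the category $\Eig_\rho$ has exactly one simple object, and this object has no non-trivial
self-extensions.
\end{thm}

Let $\fm\subset R$ be the ideal of $\rho$.

\sssec{Step 1: existence}

Take a simple $L$ over $\fm$. Then $L^\fr$ is a non-zero module over $\sB/\fm\sB$. So this category, which has countable dimension
over $\BC$, has a simple module. The endomorphisms of that module are scalars, so $\sO$ acts on it through a point $\sigma$ over $\fm$.
Thus $\sB_\sigma\ne0$. Applying Theorem~\ref{t:crystal} at $\sigma$ and at $\rho$ gives $\sB\otimes_\sO\BC(Z)\ne0$ and $\sB_\rho\ne0$.
So $\Eig_\rho$ has a simple object. Since $\sB_\rho$ has finite-dimensional Hom spaces, objects of finite length in $\Eig_\rho$ are
constructible, and simple ones have only scalar endomorphisms.

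\sssec{Step 2: a grading}

Choose $h\in\on{Lie}(S)=H^0(X,\cg_\rho)$ that separates the characters of $S$. For $F\in\Eig_\rho$, Sect.~\ref{sss:Leibniz} provides an
endomorphism $\kappa=\theta_F(h)$ of the underlying sheaf, which commutes with morphisms of eigensheaves. By \eqref{e:Leibniz},
$$\sH_V(\kappa)=1\otimes\kappa+h\otimes1\qquad\text{on }\sH_VF\simeq V\otimes F.$$

If $F$ is constructible, it is the locally finite direct sum of the generalized eigenspaces of $\kappa$. The sum over a coset of
$\langle\bar\Lambda,h\rangle\subset\BC$ is a sub-eigensheaf. So if $F$ is simple, only one coset occurs. Choosing a base point in it, we get
\begin{equation}\label{e:grading}
F=\bigoplus_{\chi\in\bar\Lambda}F_\chi,\qquad\sH_V(F_\chi)=\bigoplus_\mu V(\mu)\otimes F_{\chi-\bar\mu}.
\end{equation}
The second formula shows that all $F_\chi$ are non-zero.

\begin{lem}\label{l:pieces}
Let $F\in\Eig_\rho$ be simple. Then each $F_\chi$ is simple in $\CA^\heartsuit$, and for every $F'\in\Eig_\rho$ restriction gives a bijection
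$$\Hom_{\Eig_\rho}(F,F')\simeq\Hom_{\CA^\heartsuit}(F_\chi,F').$$
\end{lem}

\begin{proof}
The forgetful functor $\Eig_\rho\to\CA_\fm^\heartsuit$ has the left adjoint $K\mapsto K^\fr\otimes_\sO\BC_\rho$.
We have $F^\fr=\BC[\cG]\otimes F$, where $\sO$ acts through the surjection $\sO\to\BC[\cG/S]$ onto the functions on the closed orbit
of $\rho$. By \eqref{e:grading},
$$F_\chi^\fr=\bigoplus_{\psi\in\bar\Lambda}\BC[\cG]_\psi\otimes F_{\chi-\psi},$$
where $\BC[\cG]_\psi$ is the weight space for right translation by $S$. It is an invertible $\BC[\cG/S]$-module.
So the counit $F_\chi^\fr\otimes_\sO\BC_\rho\to F$, which is evaluation at $1\in\cG$, is an isomorphism. This gives the bijection.

Let $0\ne K\subset F_\chi$. Since $F$ is simple, $K^\fr\otimes_\sO\BC_\rho\to F$ is surjective. Hence $(F_\chi/K)^\fr$ has zero fiber at
$\rho$. It is an equivariant module on the homogeneous space $\cG/S$, so it vanishes. Thus $K=F_\chi$.
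\end{proof}

By the lemma, the $F_\chi$ are pairwise non-isomorphic, and non-isomorphic simple eigensheaves have no such summand in common.

\sssec{Step 3: uniqueness}

Let $F$ be simple and $\chi\in\bar\Lambda$. Choose a dominant $\lambda\in\Lambda$ and $w\in W^\Gamma$ with $w\bar\lambda=\chi$.
Let $V$ have highest weight $\lambda$. By \eqref{e:grading}, $F_0$ is a summand of $\sH_VF_\chi$. So a general point of the support of $F_0$
has a modification of type $\le\lambda$ in the support of $F_\chi$. Hence $\nu(F_\chi)\le\nu(F_0)+\bar\lambda$. Both sides are dominant, so
$$|\nu(F_\chi)|\le|\nu(F_0)|+|\chi|.$$

Thus $F$ supplies at least $N(c-|\nu(F_0)|)=(1+o(1))N(c)$ simple objects $L$ over $\fm$ with $|\nu(L)|\le c$.
By Corollary~\ref{c:count}, there are at most $(1+o(1))N(c)$ in all. So $F$ is the only simple eigensheaf.
The same corollary shows that some $F_\chi$ has deep type.

\sssec{Step 4: self-extensions}

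Let $F'\in\Eig_\rho$ be an extension of $F$ by $F$. Choose $\chi$ such that $F_\chi$ has deep type $\nu$. The corresponding generalized
eigenspace $F'_\chi$ of $\kappa$ is an extension of $F_\chi$ by $F_\chi$. Its restriction to $\Bun^\nu$ is a rank two local system $E'$ on
$\Bun_\CT^\nu$.

The sheaf $\sH^X_{V_i}F'_\chi$ is a summand of $F'\boxtimes(V_i)_\rho$, so its monodromy is semisimple. By Lemma~\ref{l:translate}, the image
of $\pi_i$ in $\pi_1(\Bun_\CT^\nu)$ acts semisimply on $E'$. These images generate this abelian group, so $E'$ splits.
The sheaf $F'_\chi$ has no subobject or quotient supported off $\Bun^\nu$, so it is the intermediate extension of $E'$.
Hence $F'_\chi\to F_\chi$ has a section. By Lemma~\ref{l:pieces}, this extends to a section of $F'\to F$ in $\Eig_\rho$.
Theorem~\ref{t:toral} is proved.\qed

\ssec{Proof of Theorem~\ref{t:main}}

Say that a non-zero linear category over a field is \emph{central simple} if the endomorphism algebra of each finite formal sum of its
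objects is zero or a finite-dimensional central simple algebra. This property is insensitive to field extensions.
Over $\BC$, it implies that the category of modules is equivalent to that of vector spaces.

Let $F$ be the simple object of $\Eig_\rho$, and choose $\eta$ with $\Psi_\eta(F)\ne0$. Then $\Psi_\eta$ is non-zero on every non-zero
eigensheaf, and it is finite-dimensional on each $Q_\xi^\rho$. So $Q^\rho_\xi$ has finite length. By Theorem~\ref{t:toral}, it is a sum of
copies of $F$. Thus $\sB_\rho$ is central simple.

By Theorem~\ref{t:crystal} at $\rho$, the category $\sB\otimes_\sO\BC(Z)$ is central simple. By the same theorem at an irreducible $\sigma$,
so is $\sB_\sigma$. Hence $\Eig_\sigma$ is equivalent to the category of vector spaces. Let $F_\sigma$ be its simple object.
By Lemma~\ref{l:test}(b), the constructible objects of $\Eig_\sigma$ are the finite sums of copies of $F_\sigma$.
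The singular support of $F_\sigma$ is nilpotent because $F_\sigma\in\CA$.\qed

\ssec{Proof of Theorem~\ref{t:family}}

Exactness can be checked at maximal ideals, so the Hecke functors are t-exact on $\CA[f^{-1}]$. The functor $F\mapsto F^\fr$ therefore
identifies $\CA[f^{-1}]^\heartsuit$ with the category of $\cG$-equivariant $\sB[f^{-1}]$-modules. Its inverse is the functor of invariants,
and it turns $\sH_V$ into tensoring with $V$.

As in Sect.~\ref{sss:B}, the isotypic components of $\sB(\eta,\xi)[f^{-1}]$ are finite over $R[f^{-1}]$. So $\sB(\eta,\xi)$ is coherent on
$Z^\irr$, by Lemma~\ref{l:Hartogs}. Its fibers have constant dimension, by Theorem~\ref{t:crystal}, so it is a vector bundle.

Choose $\xi$ such that $\sB(\xi,\xi)$ has positive rank, and let $\mathbb A$ be the opposite of this algebra, restricted to $Z^\irr$.
Each $\sB_\sigma$ is central simple, so $\mathbb A$ is Azumaya. The composition maps $\sB(\xi,\eta)\otimes\sB(\eta,\xi)\to\sB(\eta,\eta)$ are
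surjective on fibers, and hence surjective over $Z^\irr$. So evaluation at $\xi$ is an equivalence from $\sB[f^{-1}]$-modules to
$\mathbb A[f^{-1}]$-modules, compatible with the action of $\cG$.\qed

\end{document}
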